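# ON THE CHROMATIC AND CHOICE NUMBERS OF INHOMOGENEOUS RANDOM GRAPHS

Claude

*Autonomous unpublished manuscript*

We determine the first-order asymptotics of the chromatic number and of the choice number of a random graph with an arbitrary bounded kernel, at all densities for which the degrees diverge. Both are given by the same variational formula. In particular, the choice number of $G(n,p)$ is asymptotic to its chromatic number whenever $np\to\infty$ and $p$ stays away from $1$.

**1. Introduction and statement of the result.** The chromatic number $\chi$ of the random graph $G(n,p)$ was determined to first order by Bollobás [4] in the dense case and by Łuczak [16] in the sparse case. Two natural extensions of their theorem have been only partly understood.

The first concerns the *choice number* $\operatorname{ch}$. [This is the least $\ell$ such that, whenever each vertex is given a list of $\ell$ colors, there is a proper coloring in which each vertex uses a color from its list. Always $\operatorname{ch}\ge\chi$.] Kahn proved that $\operatorname{ch}\sim\chi$ for constant $p$ (see [2]). Alon, Krivelevich and Sudakov [3] and Vu [21] found the order of magnitude in the sparse case, and it has been conjectured that $\operatorname{ch}\sim\chi$ as soon as $np\to\infty$ (see [3, 14]). This was proved for $p\ge n^{-1/4+\varepsilon}$ in [14], and for $p$ down to about $n^{-1/3}$ in [9, 15]. Bounds that use only local sparseness, such as Molloy's [20], are too large by a factor of two.

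The second concerns graphs whose edge probabilities vary. Martinsson, Panagiotou, Su and Trujić [18] found $\chi$ for dense block models, and conjectured a formula for general graphons. Isaev and Kang [12] proved its upper bound, and obtained equality for graphons that are uniform limits of step functions. They also treated block models whose density decays like a small power of $n$ [13].

We settle both problems by a single theorem. As far as we know, neither had been settled before.

Fix a symmetric measurable kernel $Q:[0,1]^2\to[0,1]$ and a number $\rho_0>0$. Let $\rho=\rho_n\in(0,\rho_0]$, and put

$$d\stackrel{\rm def}{=}n\rho,\qquad L\stackrel{\rm def}{=}\log d,\qquad D\stackrel{\rm def}{=}\frac{d}{2L}.$$

We always assume that $d\to\infty$. Let $x_1,\dots,x_n$ be independent and uniform on $[0,1]$, and set $q_{ij}=Q(x_i,x_j)$. Given these points, the graph $G$ on $[n]=\{1,\dots,n\}$ has independent edges, with

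$$\mathbb P(ij\text{ is an edge}\mid x_1,\dots,x_n)=1-e^{-\rho q_{ij}}.\tag{1}$$

All measures on $[0,1]$ below are finite, nonnegative and absolutely continuous with respect to Lebesgue measure $\lambda$. We write $|\nu|$ for the total mass of $\nu$, and $Q(\nu)=\iint Q\,d\nu\,d\nu$. Put $\varphi(0)=0$ and

$$\varphi(\mu)\stackrel{\rm def}{=}\sup_{0\ne\nu\le\mu}\frac{Q(\nu)}{|\nu|},\qquad
\varphi_*(\mu)\stackrel{\rm def}{=}\inf\Big\{\sum_{k=1}^r\varphi(\mu_k):r\ge1,\ \sum_{k=1}^r\mu_k=\mu\Big\}.\tag{2}$$

[It is equivalent to let $\nu$ run over restrictions of $\mu$ to measurable sets. Indeed, indicators are weakly dense in $\{0\le f\le1\}\subset L^2(\mu)$, and $f\mapsto Q(f\mu)$ is weakly continuous there.] These definitions make sense for any bounded nonnegative kernel.

THEOREM 1. *For every kernel $Q$ and every sequence $\rho_n$ as above,*

$$\frac{\chi(G)}{D}\to\varphi_*(\lambda)\qquad\text{and}\qquad\frac{\operatorname{ch}(G)}{D}\to\varphi_*(\lambda)$$

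*in probability.*

Let $G(n,W)$ denote the graph obtained when the right-hand side of (1) is replaced by $W(x_i,x_j)$, where $W$ is symmetric, measurable and nonnegative. Parts (a) and (b) below contain the two conjectures.

COROLLARY 2. *The following hold in probability.*

(a) *If $np\to\infty$ and $\limsup p<1$, then*

$$\operatorname{ch}(G(n,p))\sim\chi(G(n,p))\sim\frac{n\log(1/(1-p))}{2\log(np)}.$$

(b) *If $\sup W<1$, then $\chi$ and $\operatorname{ch}$ of $G(n,W)$ both equal $(\varphi_*(\lambda)+o(1))\,n/(2\log n)$, where $\varphi_*$ is computed with the kernel $-\log(1-W)$.*

(c) *If $W\le1$, $p\to0$ and $np\to\infty$, then $\chi$ and $\operatorname{ch}$ of $G(n,pW)$ both equal $(\varphi_*(\lambda)+o(1))\,np/(2\log(np))$, where $\varphi_*$ is computed with the kernel $W$.*

PROOF. For (a), take $Q=1$ and $\rho=-\log(1-p)$. Then $\varphi(\mu)=|\mu|$, so $\varphi_*(\lambda)=1$. For (b), take a large constant $\rho$ and $Q=-\rho^{-1}\log(1-W)$. For (c), note that $1-e^{-pW}\le pW\le1-e^{-(1+\varepsilon)pW}$ for small $p$, and that both parameters increase when edges are added. □

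The proof is built on the idea by which Bolthausen and Kistler [5] solved the nonhierarchical version of the generalized random energy model. In that model, a configuration with prescribed energies can exist only if a first moment condition holds for *every subset* of its coordinates. These conditions, taken with strict inequality, are also sufficient. The reason is that the second moment splits according to the set on which two configurations agree, and each term is controlled by the condition for that set. For us, a color class plays the part of a configuration, and its vertices are the coordinates.

To show how this leads to (2), we go informally through the case of two blocks, which in the dense regime is covered by [18]. Let $Q$ equal $a$ inside the first half of $[0,1]$, $b\le a$ inside the second half, and $c$ across. Suppose we use $zD$ colors, and divide each class evenly between the halves. A class then has $k=2L/(z\rho)$ vertices. Consider a part of it with $sk$ vertices in the first half and $tk$ in the second. There are roughly $d^{(s+t)k}$ sets of this shape, and each is independent with probability about $\exp[-\rho k^2(as^2+2cst+bt^2)/2]$. So we need

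$$z\ \ge\ \max_{s,t\le1/2}\frac{as^2+2cst+bt^2}{s+t}=\max\Big\{\frac a2,\ \frac{a+b+2c}4\Big\}=\varphi(\lambda).$$

CASE 1. $c\le(a+b)/2$. The even division is optimal, and $\varphi_*(\lambda)=\varphi(\lambda)$. If $c<(a-b)/2$, the decisive condition comes from a proper subset of the class, and the first moment for whole classes gives the wrong answer.

CASE 2. $c>(a+b)/2$. It is cheaper to give the two halves separate palettes, and $\varphi_*(\lambda)=(a+b)/2$. This accounts for the infimum in (2).

In Section 2 we show that the subset conditions suffice at every density, and that they do so for *all* induced subgraphs simultaneously. Section 3 deduces the bound on the choice number from this. Section 4 passes from matrices to kernels and proves the lower bound.

Several ingredients are borrowed. Subset conditions for cliques and independent sets in dense inhomogeneous graphs already appear in [6, 12, 13, 18]. Combining a weak second moment bound with concentration is Frieze's idea [8], and second moments over colorings were used by Achlioptas and Naor [1]. The number of uncolored vertices as a Lipschitz variable, and the closure of a small exceptional set, come from [17]. Tail bounds for functions of lightly overlapping sets of variables are studied in [10]. Deriving choosability from a property of all induced subgraphs follows Kahn, and the return from a sample to the kernel in Section 4 is in the spirit of [6].

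**2. Second moment estimates for colorings.** In this section and the next, $(q_{ij})$ is an arbitrary deterministic symmetric matrix with entries in $[0,1]$, and $G$ has the edge probabilities (1). We write "w.h.p." for "with probability tending to one." Inequalities are asserted for $d$ large in terms of $\rho_0$ and the fixed parameters $\varepsilon,\gamma,r$. They are uniform in the matrix and in the vertex sets involved. Note that $n\ge d/\rho_0$.

For $S,U\subset[n]$, set

$$q(S)\stackrel{\rm def}{=}\sum_{i,j\in S,\ i\ne j}q_{ij},\qquad w(S)\stackrel{\rm def}{=}\frac\rho2\,q(S),\qquad\varphi_n(U)\stackrel{\rm def}{=}\max_{\varnothing\ne S\subset U}\frac{q(S)}{n|S|}.$$

The sum is over ordered pairs, and $\varphi_n(\varnothing)=0$. Thus $S$ is independent with probability $e^{-w(S)}$, and $\varphi_n(U)\le|U|/n$.

We use three standard inequalities.

*Chernoff's bound.* If $X$ is a sum of independent variables with values in $[0,b]$ and $\mathbb EX\le m$, then $\mathbb P(X>(1+t)m)\le e^{-t^2m/(3b)}$ for $0<t\le1$. The same bound holds for $\mathbb P(X<(1-t)m)$ if $\mathbb EX\ge m$.

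*Bounded differences* [19]. If $Y$ is a function of $N$ independent variables, and changing any one of them changes $Y$ by at most $1$, then

$$\mathbb Ee^{\theta(Y-\mathbb EY)}\le e^{\theta^2N/8}\quad(\theta\in\mathbb R),\qquad\mathbb P(Y\le\mathbb EY-t)\le e^{-2t^2/N}\quad(t\ge0).\tag{3}$$

*Finner's inequality* [7]. Let $F_A$ be finitely many positive functions of a family of independent variables, and let $c_A\ge0$. Suppose that, for each variable, the sum of $c_A$ over those $F_A$ that depend on it is at most $1$. Then

$$\mathbb E\prod_AF_A^{c_A}\le\prod_A(\mathbb EF_A)^{c_A}.\tag{4}$$

Our first lemma, a fractional form of Hakimi's theorem [11], replaces the conditions on all subsets by one condition per vertex.

LEMMA 3. *For every $U\subset[n]$ there are numbers $o_{ij}\ge0$, $i,j\in U$, with $o_{ii}=0$ and $o_{ij}+o_{ji}=q_{ij}$ for $i\ne j$, such that*

$$\sum_{j\in U}o_{ij}\le\frac n2\,\varphi_n(U),\qquad i\in U.$$

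PROOF. Choose the $o_{ij}$ to minimize $\sum_io_i^2$, where $o_i=\sum_jo_{ij}$. Let $S$ be the set where $o_i$ is maximal. If $i\in S$ and $j\notin S$, then $o_{ij}=0$, since otherwise moving a little weight from $o_{ij}$ to $o_{ji}$ would decrease the sum. Hence $|S|\max_io_i=q(S)/2\le n|S|\varphi_n(U)/2$. □

LEMMA 4. *W.h.p., the number $e(S)$ of edges inside $S$ satisfies*

$$e(S)\le\rho|S|^2+4L|S|\qquad\text{for all }S\subset[n].\tag{5}$$

*Whenever* (5) *holds,*

$$\operatorname{ch}(G[S])\le2\rho|S|+8L+1\qquad\text{for all }S\subset[n].\tag{6}$$

PROOF. Every edge probability is at most $\rho$, and there are at most $(ed/(\rho s))^s$ sets of size $s$. For such a set, $\mathbb Ee^{e(S)}\le e^{\rho s^2}$, so (5) fails with probability at most $d^{-4s}$. If $\rho s\ge d^{-2}$, the union bound over these sets gives $(e/d)^s$. If $\rho s<d^{-2}$, we use instead $\mathbb P(e(S)\ge2s)\le(e\rho s/4)^{2s}$, and the union bound gives $(e^3d\rho s/16)^s\le(e/d)^s$. The sum over $s\ge1$ tends to zero.

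By (5), every subgraph of $G[S]$ has a vertex of degree at most $2\rho|S|+8L$. Greedy coloring gives (6). □

The next lemma is the counterpart of Lemma 3 of [5]. It bounds the contribution of the sets on which a second coloring agrees with a given color class.

LEMMA 5. *Fix $\gamma\in(0,1)$. Let $m\ge d/L^{19}$ be an integer, and let $C\subset[n]$ satisfy $|C|\le6L^6/\rho$ and*

$$w(T)\le(1-\gamma)L|T|\qquad\text{for all }T\subset C.\tag{7}$$

*If $\tau:C\to[m]$ is uniformly distributed, then*

$$\mathbb E\exp\Big[\sum_{c=1}^mw(\tau^{-1}(c))\Big]\le\exp\big[d^{-\gamma/5}|C|\big].$$

PROOF. Put $h=d^{-\gamma/4}$, and call an integer $s$ *large* if $\rho(s-1)>h$. Large integers are at least $2$.

Let $T\subset C$ have size $s$. We always have $w(T)\le\rho s(s-1)/2$, so $w(T)\le hs$ if $s$ is not large. If $s$ is large, then

$$w(T)\le(1-\gamma/2)(s-1)L.$$

This follows from (7) when $s\ge2/\gamma$, and from $w(T)\le\rho_0(s-1)/\gamma$ otherwise. In all cases,

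$$e^{w(T)}\le\sum_{T'\subset T}f(|T'|),\qquad f(s)\stackrel{\rm def}{=}(e^h-1)^s+\mathbf 1_{\{s\text{ large}\}}\,d^{(1-\gamma/2)(s-1)}.$$

We apply this to each $\tau^{-1}(c)$ and expand the product over $c$. For given $T_1,\dots,T_m$, the probability that $T_c\subset\tau^{-1}(c)$ for all $c$ is $\prod_cm^{-|T_c|}$ if the sets are disjoint, and zero otherwise. The expectation is therefore at most

$$\Big[\sum_{T\subset C}f(|T|)m^{-|T|}\Big]^m=\Big[\Big(1+\frac{e^h-1}m\Big)^{|C|}+\sum_{s\text{ large}}\binom{|C|}s\frac{d^{(1-\gamma/2)(s-1)}}{m^s}\Big]^m.\tag{8}$$

For large $s$,

$$\binom{|C|}s\le|C|\Big(\frac{e|C|}{s-1}\Big)^{s-1}\le|C|\Big(\frac{6eL^6}h\Big)^{s-1}.$$

So the last sum in (8) is at most $(|C|/m)\sum_{s\ge2}y^{s-1}\le2y|C|/m$, where $y=6eL^{25}d^{-\gamma/4}$. Thus (8) is at most $\exp[(e^h-1+2y)|C|]$, and $e^h-1+2y\le d^{-\gamma/5}$. □

Now fix $\varepsilon\in(0,1)$. For $U\subset[n]$, let

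$$R\stackrel{\rm def}{=}\lceil L^{12}\rceil,\qquad m\stackrel{\rm def}{=}\big\lceil\big((1+\varepsilon)\varphi_n(U)+L^{-5}\big)D/R\big\rceil.\tag{9}$$

Then $m\ge d/L^{19}$. For $A\subset U$, let $Y_A$ be the least number of vertices whose removal makes $G[A]$ $m$-colorable. Let $\pi$ be the law of the random subset of $U$ that contains each vertex independently with probability $1/R$, and set

$$\overline Y_U\stackrel{\rm def}{=}R\sum_{A\subset U}\pi(A)Y_A.$$

LEMMA 6. *There is $\kappa=\kappa(\varepsilon,\rho_0)>0$ such that $\mathbb E\overline Y_U\le nd^{-\kappa}$ for all $U$.*

PROOF. Take the $o_{ij}$ of Lemma 3, and define $\gamma$ by $1-\gamma=(1+\varepsilon/2)/(1+\varepsilon)$. For $A\subset U$, $\sigma:A\to[m]$ and $i\in A$, let $N_i=\{j\in A\setminus\{i\}:\sigma_j=\sigma_i\}$. Call $i$ *good* if

$$|N_i|\le4L^6/\rho\qquad\text{and}\qquad\rho\sum_{j\in N_i}o_{ij}\le(1-\gamma)L,\tag{10}$$

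and *bad* otherwise. This does not depend on $G$. Let $\beta(A)$ be the mean number of bad vertices for uniform $\sigma$.

Suppose $A$ has law $\pi$ and $\sigma$ is uniform. Given $i\in A$, the other vertices of $U$ belong to $N_i$ independently, with probability $1/(Rm)$. By (9) and Lemma 3, the two left-hand sides in (10) have means at most $2L^6/\rho$ and $L/(1+\varepsilon)$. Their summands are bounded by $1$ and $\rho_0$, respectively. By Chernoff's bound, $i$ is bad with probability at most $d^{-\kappa'}$, for some $\kappa'=\kappa'(\varepsilon,\rho_0)>0$. Therefore

$$R\sum_A\pi(A)\beta(A)\le nd^{-\kappa'}.\tag{11}$$

Next, fix $A\ne\varnothing$. Let $C_l(\sigma)$ be the set of good vertices of color $l$. It has at most $4L^6/\rho+1\le6L^6/\rho$ elements. It also satisfies (7), because $w(T)=\rho\sum_{i,j\in T}o_{ij}$.

Let $I_\sigma$ be the event that all the $C_l(\sigma)$ are independent in $G$. Let $\Sigma$ be the set of $\sigma$ with at most $2\beta(A)$ bad vertices, and put

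$$Z\stackrel{\rm def}{=}m^{-|A|}\sum_{\sigma\in\Sigma}\frac{\mathbf 1_{I_\sigma}}{\mathbb P(I_\sigma)}.$$

Markov's inequality gives $\mathbb EZ\ge1/2$. A pair that is required to be a nonedge by both $I_\sigma$ and $I_\tau$ lies in some $C_l(\sigma)\cap\tau^{-1}(c)$. Hence

$$\frac{\mathbb P(I_\sigma\cap I_\tau)}{\mathbb P(I_\sigma)\mathbb P(I_\tau)}\le\prod_{l=1}^m\exp\Big[\sum_{c=1}^mw\big(C_l(\sigma)\cap\tau^{-1}(c)\big)\Big].$$

For fixed $\sigma$ and uniform $\tau:A\to[m]$, the factors are independent. Lemma 5 gives $\mathbb EZ^2\le\exp[d^{-\gamma/5}|A|]$, and so

$$\mathbb P(Y_A\le2\beta(A))\ge\mathbb P(Z>0)\ge\frac{(\mathbb EZ)^2}{\mathbb EZ^2}\ge\frac14\exp\big[-d^{-\gamma/5}|A|\big].$$

Group the pairs in $A$ according to their larger endpoint. Changing the edges in one group changes $Y_A$ by at most $1$, so (3) applies with $N=|A|$. Comparing it with the last display, we get

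$$\mathbb EY_A\le2\beta(A)+d^{-\gamma/10}|A|+\sqrt{|A|}.$$

We average over $A$, using (11) and $\sum_A\pi(A)|A|\le n/R$:

$$\mathbb E\overline Y_U\le2nd^{-\kappa'}+nd^{-\gamma/10}+\sqrt{nR}.$$

As $n\ge d/\rho_0$, the lemma follows. □

The reason for averaging over $A$ is that $\overline Y_U$ is concentrated well enough for a union bound over all $2^n$ sets $U$.

PROPOSITION 7. *For every $\varepsilon\in(0,1)$, w.h.p.,*

$$\chi(G[U])\le\big((1+\varepsilon)\varphi_n(U)+L^{-4}\big)D\qquad\text{for all }U\subset[n].\tag{12}$$

PROOF. Fix $U$. The variable $Y_A$ depends only on the pairs inside $A$, and each pair of $U$ lies inside $A$ with $\pi$-probability $R^{-2}$. We may therefore use (4) with $c_A=R^2\pi(A)$ and $F_A=\exp[\theta(Y_A-\mathbb EY_A)/R]$. Together with (3), this yields

$$\mathbb E\exp\big[\theta(\overline Y_U-\mathbb E\overline Y_U)\big]\le\exp\Big[\sum_AR^2\pi(A)\frac{\theta^2|A|}{8R^2}\Big]\le\exp\Big[\frac{\theta^2n}{8R}\Big].$$

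Taking $\theta=4\sqrt R$, we obtain

$$\mathbb P\big(\overline Y_U\ge\mathbb E\overline Y_U+n/\sqrt R\big)\le e^{-2n}.$$

By Lemma 6 and the union bound, w.h.p. $\overline Y_U\le2nL^{-6}$ for all $U$. Assume this and (5).

Distribute the vertices of $U$ independently and uniformly over $R$ parts $A_1,\dots,A_R$. Each part has law $\pi$, so the mean of $\sum_kY_{A_k}$ over the choice of parts is $\overline Y_U$. Choose the parts so that this sum is at most $2nL^{-6}$, and give each part its own $m$ colors. At most $2nL^{-6}$ vertices remain, and we color them with new colors by (6). The total number of colors is at most

$$Rm+4dL^{-6}+8L+1,$$

which by (9) is at most the right-hand side of (12). □

**3. The list coloring problem.** In this section $\varepsilon\in(0,1/5]$ is fixed, and $G$ is any graph satisfying (5) and (12). All randomness is auxiliary. We divide the colors into batches, and show that each batch lowers the potential $\psi$ of the uncolored set by $\delta$, where

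$$\psi(U)\stackrel{\rm def}{=}\varphi_n(U)+\varepsilon\frac{|U|}n,\qquad\delta\stackrel{\rm def}{=}L^{-3}.$$

Here and in Section 4 we use the inequality

$$\min\{t^2,\ \alpha t+\beta\}\le(\alpha+\sqrt\beta\,)\,t,\qquad t,\alpha,\beta\ge0.\tag{13}$$

To check it, distinguish the cases $t\le\sqrt\beta$ and $t>\sqrt\beta$.

LEMMA 8. *Suppose that $\psi(U)\ge\delta/\varepsilon$, and that each vertex of $U$ has a list of at least $(1+5\varepsilon)\delta D$ colors. Then there is $U'\subset U$ with $\psi(U')\le\psi(U)-\delta$ such that $G[U\setminus U']$ can be properly colored from the lists.*

PROOF. Shorten all lists to exactly $b=\lceil(1+5\varepsilon)\delta D\rceil$ colors. Take an optimal ordinary coloring of $G[U]$, and cut its classes into pieces of size at most $\lceil n/\sqrt d\rceil\le2n/\sqrt d$. This can be done with at most $\sqrt d$ additional classes. By (12) and $\varepsilon\psi(U)\ge L^{-3}$, the resulting number $m$ of classes satisfies

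$$m\le(1+2\varepsilon)\psi(U)D.$$

Let every color choose one of these classes, independently and uniformly. If a color in the list of $i$ chooses the class of $i$, give $i$ such a color. This partial coloring is proper. Let $U'$ be the set of uncolored vertices, and $\xi_i$ the indicator of $i\in U'$. Then

$$\mathbb E\xi_i=\zeta\stackrel{\rm def}{=}(1-1/m)^b\le\frac m{m+b}.$$

If $i$ and $j$ lie in different classes, a color common to their lists misses both with probability $1-2/m\le(1-1/m)^2$. Hence $\operatorname{cov}(\xi_i,\xi_j)\le0$. With the $o_{ij}\in[0,1]$ of Lemma 3, it follows that $\operatorname{var}\sum_jo_{ij}\xi_j\le2n^2/\sqrt d$ for every $i$. So

$$\Theta\stackrel{\rm def}{=}\sum_{i\in U}\Big|\sum_{j\in U}o_{ij}(\xi_j-\zeta)\Big|\qquad\text{satisfies}\qquad\mathbb E\Theta\le\sqrt2\,n^2d^{-1/4}.$$

For every $S\subset U'$,

$$q(S)\le2\sum_{i\in S}\sum_{j\in U}o_{ij}\xi_j\le\zeta n\varphi_n(U)|S|+2\Theta.$$

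Since also $q(S)\le|S|^2$, (13) gives $\varphi_n(U')\le\zeta\varphi_n(U)+\sqrt{2\Theta}/n$. Therefore

$$\mathbb E\psi(U')\le\zeta\psi(U)+2d^{-1/8}.$$

On the other hand,

$$(1-\zeta)\psi(U)\ge\Big(\frac{(1+2\varepsilon)D}b+\frac1{\psi(U)}\Big)^{-1}\ge\delta\Big(\frac{1+2\varepsilon}{1+5\varepsilon}+\varepsilon\Big)^{-1}\ge\Big(1+\frac\varepsilon2\Big)\delta.$$

As $2d^{-1/8}\le\varepsilon\delta/2$, some outcome has $\psi(U')\le\psi(U)-\delta$. □

PROPOSITION 9. *Fix $r\ge1$. For every partition $[n]=V_1\cup\dots\cup V_r$,*

$$\operatorname{ch}(G)\le\Big(\sum_{k=1}^r\varphi_n(V_k)+12\varepsilon\Big)D.$$

PROOF. Write $\Phi=\sum_k\varphi_n(V_k)$, so that $\Phi\le1$, and put

$$M=\lceil(\Phi+2\varepsilon)/\delta\rceil,\qquad\ell=\lceil(1+7\varepsilon)\delta DM\rceil.$$

Then $\varepsilon D\le\ell\le(\Phi+12\varepsilon)D$. Let arbitrary lists of size $\ell$ be given.

Assign each color independently and uniformly to one of $M$ batches. Call a vertex *poor* if its list has fewer than $(1+6\varepsilon)\delta D$ colors in some batch. Since $M=O(L^3)$ and $\delta D=d/(2L^4)$, Chernoff's bound shows that a vertex is poor with probability at most $1/d$. Fix an assignment for which the set $B_0$ of poor vertices has size at most $n/d=1/\rho$.

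Starting from $B_0$, repeatedly add a vertex that has at least $10L$ neighbors in the current set, and let $B$ be the final set. If $B_0$ is empty, so is $B$. Otherwise fewer than $|B_0|$ vertices are added. Indeed, after $|B_0|$ steps we would have a set of size $2|B_0|\le2/\rho$ with at least $10L|B_0|$ edges, whereas (5) allows only $(4+8L)|B_0|$. Thus $|B|\le2/\rho$, and by (6) we can color $B$ from its lists.

From the list of each vertex outside $B$, delete the colors of its neighbors in $B$. Fewer than $10L$ colors are lost, so the vertex keeps at least $(1+5\varepsilon)\delta D$ colors in every batch.

Now treat the sets $V_k\setminus B$ in turn. Apply Lemma 8 to the uncolored part of the set, with a new batch each time, until its potential falls below $\delta/\varepsilon$. Different batches have no color in common, so the coloring stays proper. The number of batches used is at most

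$$\sum_k\psi(V_k)/\delta=(\Phi+\varepsilon)/\delta.$$

At least $\varepsilon/\delta$ batches are left, and they provide every uncolored vertex with at least $\varepsilon D$ colors. By the definition of $\psi$, at most $r\delta n/\varepsilon^2$ vertices are uncolored. By (6), they induce a graph with choice number $O(D/L^2)\le\varepsilon D$. So the coloring can be completed. □

**4. The variational problem.** We return to $q_{ij}=Q(x_i,x_j)$. Since the preceding estimates are uniform in the matrix, they apply conditionally on the $x_i$.

Divide $[0,1]$ into $K$ equal intervals, which we call *cells*. Let $Q_K$ be the kernel obtained by averaging $Q$ over products of cells. Then $\|Q-Q_K\|_1\to0$ as $K\to\infty$.

LEMMA 10. *For every $\eta>0$, w.h.p. $\operatorname{ch}(G)\le(\varphi_*(\lambda)+\eta)D$.*

PROOF. Choose $\mu_1+\dots+\mu_r=\lambda$ with $\sum_k\varphi(\mu_k)\le\varphi_*(\lambda)+\eta/3$. Put each vertex $i$ independently into $V_k$ with probability $(d\mu_k/d\lambda)(x_i)$. Let $h=\eta/(9r)$, and fix $K$ with $\|Q-Q_K\|_1\le h^2$. By Chebyshev's inequality, w.h.p.,

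$$\frac1{n^2}\sum_{i\ne j}|Q-Q_K|(x_i,x_j)\le2h^2,\qquad\sum_k\sum_{\text{cells }J}\Big|\frac{\#\{i\in V_k:x_i\in J\}}n-\mu_k(J)\Big|\le h^2.$$

Assume these bounds. Let $S\subset V_k$, and put $s_J=\#\{i\in S:x_i\in J\}/n$. By scaling $\mu_k$ on each cell, we obtain $\nu\le\mu_k$ with $\nu(J)=\min\{s_J,\mu_k(J)\}$. Then $|\nu|\le|S|/n$ and $\sum_J|s_J-\nu(J)|\le h^2$. Using $\nu\le\lambda$, we get

$$\frac{q(S)}{n^2}\le Q_K(\nu)+4h^2\le Q(\nu)+5h^2\le\varphi(\mu_k)\frac{|S|}n+5h^2.$$

By (13), $\varphi_n(V_k)\le\varphi(\mu_k)+3h$. Hence $\sum_k\varphi_n(V_k)\le\varphi_*(\lambda)+2\eta/3$. The claim follows from Lemma 4 and Propositions 7 and 9, with $\varepsilon$ small enough. □

For the lower bound we use the necessity of the subset conditions, as in Lemma 2(c) of [5].

LEMMA 11. *With probability at least $1-1/d$, every independent set $S$ of $G$ satisfies*

$$w(T)\le L|T|+\rho^{-1}+L\qquad\text{for all }T\subset S.\tag{14}$$

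PROOF. Subsets of independent sets are independent. Given the $x_i$, the expected number of independent sets $T$ that violate the inequality is at most

$$\sum_{T\subset[n]}d^{-|T|}e^{-1/\rho-L}=(1+1/d)^ne^{-1/\rho}d^{-1}\le d^{-1}.\qquad\square$$

A fixed step function cannot replace $Q$ here, since a color class may pick out pairs on which the two kernels differ. We therefore let the cells depend on $n$, and turn the coloring itself into a decomposition of a measure.

Choose $K=K(n)$ with $\|Q-Q_K\|_1\le n^{-3}$. Let $u_i$ be the uniform probability measure on the cell containing $x_i$, and set

$$\mu_S\stackrel{\rm def}{=}\frac1n\sum_{i\in S}u_i,\qquad X_n\stackrel{\rm def}{=}\varphi_*(\mu_{[n]}).$$

LEMMA 12. (a) *$0\le X_n\le1$ and $\mathbb EX_n\ge\varphi_*(\lambda)$.*

(b) *W.h.p., $X_n\le(1+O(L^{-1/2}))\,\chi(G)/D$.*

PROOF. (a) We have $\varphi_*(\mu)\le\varphi(\mu)\le|\mu|$. By (2), $\varphi_*$ is subadditive and positively homogeneous. The random measure $\mu_{[n]}$ takes finitely many values and has mean $\lambda$. Hence $\varphi_*(\lambda)\le\mathbb E\varphi_*(\mu_{[n]})$.

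(b) Let

$$\Xi\stackrel{\rm def}{=}\sum_{i\ne j}\iint|Q-q_{ij}|\,du_i\,du_j.$$

Each term has mean at most $2\|Q-Q_K\|_1$, so $\mathbb P(\Xi>1)\le2/n$. Assume that $\Xi\le1$ and that the conclusion of Lemma 11 holds.

Let $S$ be independent, and let $\nu=f\mu_S$ with $0\le f\le1$. Put $t_i=\int f\,du_i$ and $t=\sum_{i\in S}t_i=n|\nu|$. Average (14) over the random set $T\subset S$ that contains each $i$ independently with probability $t_i$. This gives

$$\sum_{i,j\in S,\ i\ne j}q_{ij}t_it_j\le\frac2\rho\big(Lt+\rho^{-1}+L\big).$$

Now expand $n^2Q(\nu)$ as a sum over $i,j\in S$. The terms with $i=j$ contribute at most $t$. The others contribute at most the left-hand side above plus $\Xi$. So

$$n^2Q(\nu)\le\Big(\frac{2L}\rho+1\Big)t+\frac2{\rho^2}+\frac{2L}\rho+1.$$

Also $n^2Q(\nu)\le t^2$. By (13) and $\rho\le\rho_0$,

$$\varphi(\mu_S)\le\frac1n\Big(\frac{2L}\rho+O\Big(\frac{\sqrt L}\rho\Big)\Big)=\frac{1+O(L^{-1/2})}D.$$

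The measures $\mu_S$ of the classes of an optimal coloring sum to $\mu_{[n]}$, which proves (b). □

We can now finish the proof of Theorem 1. By Lemmas 10 and 12(b), for every $\eta>0$, w.h.p.,

$$(1-O(L^{-1/2}))\,X_n\le\frac{\chi(G)}D\le\frac{\operatorname{ch}(G)}D\le\varphi_*(\lambda)+\eta.\tag{15}$$

As $X_n$ is bounded, this implies $\mathbb E(X_n-\varphi_*(\lambda))^+\to0$. By Lemma 12(a), the negative part of $X_n-\varphi_*(\lambda)$ has no larger mean than the positive part. Hence $X_n\to\varphi_*(\lambda)$ in probability, and (15) gives both assertions of the theorem. □

REMARK 13. Since Theorem 1 holds along every sequence with $d\to\infty$, it also covers large constant degrees. For each $\eta>0$ there is $d_0=d_0(Q,\rho_0,\eta)$ such that, whenever $n\rho\ge d_0$, both $\chi(G)/D$ and $\operatorname{ch}(G)/D$ are within $\eta$ of $\varphi_*(\lambda)$ with probability at least $1-\eta$. If $\varphi_*(\lambda)=0$, as for a bipartite kernel, the theorem says only that both numbers are $o(d/\log d)$.
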